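\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dto}{\overset{d}{\to}}
\newcommand{\pto}{\overset{\P}{\to}}
\newcommand{\Op}{O_{\P}}
\newcommand{\op}{o_{\P}}
\newcommand{\Tp}{\Theta_{\P}}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fil}{\mathscr F}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title{Attractors and scaling limits of critical Kauffman networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

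\begin{abstract}
Kauffman conjectured in 1969 that a critical random Boolean network with $n$ gates typically has about $\sqrt n$ attractors, of length about $\sqrt n$. The corresponding mean values are known to be superpolynomial. We treat typical networks. We prove that the number of attractors is $\exp(\Tp(n^{1/3}))$, and that with high probability the attractor reached from a random state has length at least $\exp(c\log^2 n)$, where the order $\log^2n$ cannot be raised. Under asynchronous updating the number of attractors is $n^{(\log 2)/6+\op(1)}$. We also find the joint scaling limit of the numbers of unfrozen and of relevant gates throughout the critical window. The proofs explore the network from its smaller, unfrozen side.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

A Kauffman network is a finite dynamical system drawn at random. It consists of $n$ Boolean gates, each of which reads $K$ gates and applies a random function to what it reads. Kauffman \cite{Kau69} proposed it as a model of gene regulation, in which an attractor stands for a cell type. It has since become a standard example of a transition between ordered and chaotic dynamics; see \cite{Dro08} for a review.

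\begin{defi}[Kauffman network]
Fix $K\ge2$ and a law $\mu$ on the functions $\{0,1\}^K\to\{0,1\}$. Each \emph{gate} $v\in[n]$ has $K$ \emph{slots}. Slot $i$ reads an \emph{input} $I_v(i)$, uniform in $[n]$, and the gate carries a function $\varphi_v$ with law $\mu$. All these choices are independent. The \emph{synchronous dynamics} on $\{0,1\}^n$ is
\[
x_v(t+1)=\varphi_v\big(x_{I_v(1)}(t),\dots,x_{I_v(K)}(t)\big),\qquad v\in[n],
\]
and its \emph{attractors} are its periodic orbits. In the \emph{asynchronous dynamics} one uniformly chosen gate is updated at each step, and the attractors are the closed communicating classes of this Markov chain.
\end{defi}

The \emph{classical network} has $K=2$ and $\mu$ uniform on the sixteen functions. We write $A_n$ and $A_n^{\rm as}$ for the numbers of synchronous and asynchronous attractors, and $L_n^{\max}$ for the length of the longest synchronous attractor. Finally, $L_n$ is the length of the synchronous attractor reached from an initial state that is independent of the network, for instance a uniform one.

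At criticality most gates play no part in the long-term behaviour. They are discarded by two reductions, which we take from \cite{BilSju01,Fly88,KauMihDro05}.

\begin{defi}[Unfrozen and relevant gates]\label{def:frozen}
Put $\Uc_0=[n]$. Given $\Uc_j$ and a value for each gate outside it, substitute these values into all the slots that read those gates. Let $\Uc_{j+1}$ be the set of gates whose function is still non-constant in its remaining slots. Every other gate receives its constant as value. The sets $\Uc_j$ decrease to the set $\Uc$ of \emph{unfrozen} gates, and the other gates are \emph{frozen}.

For $v\in\Uc$, substitute all the frozen values into $\varphi_v$. For each slot $i$ on which the result depends, draw an \emph{arrow} from $v$ to the \emph{target} $I_v(i)\in\Uc$. Let $d_v\ge1$ be the number of arrows of $v$, and call $v$ \emph{branching} if $d_v\ge2$. The set $\Rc$ of \emph{relevant} gates is the largest subset of $\Uc$ in which every gate is the target of an arrow from that subset.
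\end{defi}

We put $U=|\Uc|$ and $R=|\Rc|$, and write $B$ for the number of branching gates in $\Rc$. By induction on $j$, whatever the initial state of the synchronous dynamics,
\begin{equation}\label{eq:settle}
\text{a gate outside $\Uc_j$ holds its frozen value at all times $t\ge j$.}
\end{equation}

\subsection{The phase transition in the Kauffman network}

We consider laws $\mu$ that are invariant under permuting the slots and under negating any one slot. Let $a_j$ be the probability that $\varphi(y_1,\dots,y_j,0,\dots,0)$ is non-constant, and put
\begin{equation}\label{eq:f}
f(x)=\sum_{j=1}^K\binom Kj a_jx^j(1-x)^{K-j}.
\end{equation}
The slope $f'(0)=Ka_1$ is the mean sensitivity of a gate. Following Derrida and Pomeau \cite{DerPom86}, the network is called critical when this slope is $1$. We work in the following window.

\begin{cond}[Critical window]\label{cond}
The laws $\mu_n$ have the invariance above and converge to a law $\mu$. The polynomials $f_n$ and $f$ of $\mu_n$ and $\mu$ satisfy, for some $\lambda\in\mathbb R$,
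\[
f_n'(0)=1+\lambda n^{-1/3}+o(n^{-1/3}),\qquad f(x)=x-x^2h(x)\quad\text{with $h>0$ on $[0,1]$}.
\]
We put $\beta=h(0)$ and $\gamma=\binom K2\,\mu\big(\varphi(y_1,y_2,0,\dots,0)\text{ depends on both variables}\big)$.
\end{cond}

For $K=2$, the requirement on $f$ says that constant functions and parity functions (exclusive or, and its negation) have the same positive probability, which is then $\beta$. The classical network has $\lambda=0$, $\beta=1/8$ and $\gamma=5/8$. Another standard choice is a truth table with independent entries of bias $p$, where $2Kp(1-p)=1$. It satisfies the condition for $K=3$ and $K=4$, with $h(x)\approx 0.167-0.017x$ and $h(x)\approx 0.188-0.248x+0.140x^2$ respectively.

On the basis of simulations, Kauffman \cite{Kau69} conjectured that in the classical network the typical values of $A_n$ and $L_n$ are both of order $\sqrt n$. \L uczak and Cohen \cite{LucCoh91} began the rigorous study of this network. Lynch \cite{Lyn95} proved that almost all its gates stabilise while the cycle length is unbounded. The two main results on the conjecture concern expectations, and are due to Lynch and to Samuelsson and Troein:

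\begin{thm}[Mean values in the classical network \cite{Lyn95,SamTro03}]
With a uniform initial state, $\E[L_n]$ grows faster than every power of $n$. The same holds for $\E[A_n]$.
\end{thm}

These means can be carried by rare networks, so they do not decide the conjecture. A detailed picture has been proposed in the physics literature. Socolar and Kauffman \cite{SocKau03} predicted that $U$ and $R$ have orders $n^{2/3}$ and $n^{1/3}$. Kaufman, Mihaljev and Drossel \cite{KauMihDro05} derived these orders from diffusion approximations and scaling arguments. They also argued that $B$ stays bounded and that the mean number and length of attractors are superpolynomial. See \cite{MihDro06} for larger $K$, and \cite{SamSoc06} for a computation of the scaling function of $U$. For the asynchronous dynamics, Greil and Drossel \cite{GreDro05} predicted a power law for the mean number of attractors, and Rozum et al.\ \cite{Roz21} measured its exponent as $0.12\pm0.05$.

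As far as we know, neither the order of $\log A_n$ for a typical network, nor a superpolynomial lower bound on the typical value of $L_n$, nor the asynchronous exponent has been proved. Our main result provides all three, and refutes both halves of Kauffman's conjecture.

\begin{thm}[Attractors of critical networks]\label{thm:main}
Under Condition \ref{cond} the following hold as $n\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item $\log A_n=\Tp(n^{1/3})$.
\item There is $c>0$ such that $L_n\ge\exp(c\log^2n)$ with high probability.
\item $\log L_n^{\max}\ge(\frac1{18}-\op(1))\log^2n$. Moreover, $\P(B=0)$ has a positive limit, and on the event $\{B=0\}$,
\[
\log L^{\max}_n=\big(\tfrac1{18}+\op(1)\big)\log^2n,\qquad \log_2A_n=R-\Op(\log^2n).
\]
\item $A_n^{\rm as}=n^{(\log2)/6+\op(1)}$. More precisely,
\[
\frac{\log_2A_n^{\rm as}-\frac16\log n}{\big(\frac16\log n\big)^{1/2}}\dto\mathcal N(0,1).
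\]
\end{enumerate}
\end{thm}

By (iii), the order $\log^2n$ in (ii) is the best possible for a bound that holds with high probability. The exponent in (iv) is $(\log 2)/6=0.1155\ldots$. It describes a typical network, whereas the measurement in \cite{Roz21} is of an average.

We also obtain the scaling limit of the two reductions. Let $W$ be a standard Brownian motion, and let $\Pi,\Pi'$ be Poisson processes of rate one, all three independent. Define
\begin{equation}\label{eq:limits}
\begin{split}
\zeta&=\sup\{t\ge0:W(t)+\lambda t-\beta t^2\ge0\},\\
\theta_\alpha&=\sup\{t\ge0:\Pi(\alpha t)\ge\Pi'(t^2/2)\},\qquad\alpha\ge0.
\end{split}
\end{equation}
These variables lie in $(0,\infty)$ almost surely.

\begin{thm}[Scaling limit of the unfrozen and relevant gates]\label{thm:main2}
Under Condition \ref{cond}, with $\alpha=\gamma\zeta^{3/2}$,
\[
\big(n^{-2/3}U,\ n^{-1/3}R,\ B\big)\dto\big(\zeta,\ \zeta^{1/2}\theta_\alpha,\ \Pi(\alpha\theta_\alpha)\big).
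\]
\end{thm}

\subsection*{Notation}
Logarithms without a subscript are natural. An event holds with high probability (w.h.p.) if its probability tends to $1$. We write $X_n=\Op(b_n)$ if $X_n/b_n$ is tight, $X_n=\op(b_n)$ if it tends to $0$ in probability, and $X_n=\Tp(b_n)$ if it is tight in $(0,\infty)$. The positive constants $c,C$ may change from line to line and do not depend on $n$. For a permutation $\pi$, we write $\ord\pi$ for its order and $\cyc\pi$ for its number of cycles.

\subsection{Comparison with other models}

A Brownian motion with parabolic drift governs the critical Erd\H os--R\'enyi graph \cite{Ald97} and the critical random intersection graph \cite{Fed19}. In those models each excursion represents a component. Here only the last zero matters, because the exploration is read in the direction opposite to the one in which gates freeze.

The closest solved model is the critical network with $K=1$, where every gate copies or negates its input \cite{DroMihGre05,FlyKja88}. It is a random mapping with signs, and its periods come from least common multiples of cycle lengths. The same mechanism is at work for $K\ge2$, inside the much smaller set $\Uc$:

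\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & $K=1$ & $K\ge2$\\
\hline
unfrozen gates & $n$ & $n^{2/3}$\\
relevant gates & $n^{1/2}$ & $n^{1/3}$\\
logarithm of the lcm of the loop lengths & $\frac18\log^2n$ & $\frac1{18}\log^2n$\\
\hline
\end{tabular}
\end{center}

\medskip
One difficulty has no counterpart for $K=1$. While the other gates are still freezing, they can overwrite the bits that circulate on a cycle. The state in which a cycle ends up is therefore not uniform, and could have a short period. Part (ii) of Theorem \ref{thm:main} requires control of this transient.

Two questions remain open. When $B>0$, we only know that $\log L_n$ lies between the orders $\log^2n$ and $n^{1/3}$. Also, Condition \ref{cond} fails for biased truth tables with $K=5$, where propagating constants no longer freezes most of the network (compare \cite{MolDro12}). We make no claim about such networks.

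\subsection{Outline of the proof}

We take our strategy from Federico's analysis of the random intersection graph \cite{Fed19}. When a structure has two sides of very different sizes, he uses its symmetry to run the exploration from the smaller side. He then applies the martingale central limit theorem as in \cite{Ald97}, and recovers the remaining counts by concentration.

Both reductions in Definition \ref{def:frozen} start from the larger side, and the objects of interest appear only in their last steps. We reverse them. In Section \ref{sec:expl} we rebuild the network from its unfrozen side, using independent thresholds in the manner of Sellke \cite{Sel83}. There we also prove the main theorems, subject to five results that occupy the rest of the paper.

Section \ref{sec:mclt} contains the Brownian limit of the first exploration. In Section \ref{sec:rel} we reverse the second reduction, by a device close to the random deletion of half-edges in \cite{JanLuc07}, and describe the cycles. Section \ref{sec:trans} deals with the transient.

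\section{Exploration of the network and related objects}\label{sec:expl}

\subsection{The exploration process}

We let each slot choose a position first, and decide afterwards which gate occupies that position.

\begin{defi}[Exploration from the unfrozen side]\label{def:expl}
For $v\in[n]$, let $\chi_v$ have law $\mu_n$, and let the \emph{labels} $\xi_{v,1},\dots,\xi_{v,K}$ be uniform in $[n]$, all independently. For $0\le m\le n$, let $\chi_v^{(m)}$ be $\chi_v$ with $0$ substituted into each slot whose label exceeds $m$. Put
\[
\tau_v=\min\{m:\chi_v^{(m)}\text{ is non-constant}\},\qquad N(m)=|\{v:\tau_v\le m\}|,
\]
with $\min\varnothing=\infty$, and let $U^*=\max\{m\le n:N(m)\ge m\}$. Since $N$ is non-decreasing, $N(U^*)=U^*$.

Give the \emph{positions} $1,\dots,U^*$ to the gates with $\tau_v\le U^*$, in the order of their names. Give the other positions to the other gates in increasing order of $\tau_v$, breaking ties by name. Let $g(m)$ be the gate at position $m$. For $m>U^*$ we have $N(m)<m$, so $\tau_{g(m)}>m$, and $\chi_{g(m)}^{(m)}$ is a constant $\kappa(m)$.

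Finally, put $I_v(i)=g(\xi_{v,i})$. Let $\varphi_v$ be $\chi_v$ with slot $i$ negated whenever $\xi_{v,i}>U^*$ and $\kappa(\xi_{v,i})=1$.
\end{defi}

\begin{lem}[The exploration builds the network]\label{lem:build}
The pair $(\varphi,I)$ is a Kauffman network with law $\mu_n$. Put $m_0=n$ and $m_{j+1}=N(m_j)$. Then $\Uc_j$ is the set of gates with position at most $m_j$. In particular $U=U^*$ and $\Uc=\{v:\tau_v\le U\}$.
\end{lem}

\begin{proof}
Let $m\ge U^*$. For each $m'>m$, substitute $\kappa(m')$ into the slots of $\varphi_v$ that read $g(m')$. The result is $\chi_v^{(m)}$, up to negations of the remaining slots.

We claim that $(\varphi,I)$ determines $(\chi,\xi)$. Suppose that $m\ge U^*$ and that $g(m')$ and $\kappa(m')$ are known for all $m'>m$. By the previous paragraph we know $\max(\tau_v,m)$ for every $v$, and hence $N(m)$. If $N(m)\ge m$, then $m=U^*$ and the remaining positions are known. Otherwise the sorting rule gives $g(m)$, and the substitution gives $\kappa(m)$. Starting from $m=n$ we recover $g$ and $\kappa$, and then $\xi$ and $\chi$.

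Thus $(\chi,\xi)\mapsto(\varphi,I)$ is an injection of a finite set into itself, hence a bijection. It preserves probabilities, since $\mu_n$ is invariant under negating slots.

Suppose next that $m_j\ge U^*$, that $\Uc_j$ consists of the positions up to $m_j$, and that the other gates have received the values $\kappa$. Then $\Uc_{j+1}=\{v:\tau_v\le m_j\}$. This is the set of positions up to $m_{j+1}$, and $U^*\le m_{j+1}\le m_j$. A gate at a position $m\in(m_{j+1},m_j]$ receives the value $\kappa(m)$, because $\chi_v^{(m)}$ is a restriction of $\chi_v^{(m_j)}$. The sequence $m_j$ decreases to a fixed point of $N$, which must be $U^*$.
\end{proof}

From now on the network is built in this way. Let $\Fil$ be the $\sigma$-algebra generated by $\Uc$ and $(\tau_v)_{v\notin\Uc}$. The positions and the numbers $m_j$ are $\Fil$-measurable.

\begin{lem}[Conditional independence]\label{lem:indep}
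\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Given $\Fil$, the pairs $(\chi_v,\xi_v)$ are independent. Each has its original law, conditioned on $\tau_v\le U$ if $v\in\Uc$, and on the value of $\tau_v$ otherwise.
\item Given $\Fil$, all the functions $\chi_v$, and all the labels exceeding $U$ together with their slots, the targets of the arrows are independent and uniform in $\Uc$.
\item Choose some gates with $d_v=1$, as a function of $\Fil$ and the arrows, and negate the slots that carry their arrows. This preserves the conditional law given $\Fil$ and the arrows. It changes no label, arrow, set $\Uc_j$ or frozen value.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Uc$ and the thresholds outside it determine $N$ on $[U,n]$. Each atom of $\Fil$ is therefore an intersection of events $\{\tau_v\le m\}$ and $\{\tau_v=t_v\}$, one for each gate, and (a) follows.

The event $\{\tau_v\le U\}$, and the set of slots that carry arrows, depend on the labels only through the set of slots with label at most $U$. The labels of these slots thus stay independent and uniform in $[U]$, which gives (b).

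For (c), such a slot is not substituted in $\chi_v^{(m)}$ for any $m\ge U$. Negating it is a measure-preserving involution that does not affect $\max(\tau_v,U)$ or the slots on which $\chi_v^{(U)}$ depends.
\end{proof}

\subsection{The adapted process}

We follow the exploration from position $0$ upwards, through the process
\[
S_n(m)=N(m)-m,\qquad 0\le m\le n.
\]
It is adapted to the filtration generated by $N$, and $U$ is its last zero. The thresholds are independent, and by \eqref{eq:f},
\[
F_m:=\P(\tau_v\le m)=f_n(m/n).
\]

We also need the simplest cycles formed by the arrows. A \emph{loop} is a directed cycle of arrows that contains no branching gate. Distinct loops are disjoint. Let $\Lambda$ be the number of gates on loops, and let $\pi$ be the permutation that the arrows induce on them.

Once the frozen gates hold their values, each gate of a loop copies or negates its target. A loop is \emph{positive} if it has an even number of negations, and \emph{negative} otherwise. Let $\cyc^+$ be the number of positive loops. The next lemma is deterministic. Its last bound is a case of the feedback set bound for asynchronous networks \cite{Ric09}, and we include the short proof.

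\begin{lem}[Attractors and loops]\label{lem:det}
In every network,
\[
\frac{2^\Lambda}{2\ord\pi}\le A_n\le2^R,\qquad \ord\pi\le L_n^{\max}\le 2^R,\qquad 2^{\cyc^+}\le A_n^{\rm as}\le2^{\cyc^++B}.
\]
If $B=0$, then $R=\Lambda$ and $L_n^{\max}\le2\ord\pi$.
\end{lem}

\begin{proof}
By maximality, $\Rc$ contains every directed cycle and the targets of all its own arrows. On a periodic trajectory the frozen gates hold their values, so $\Rc$ evolves autonomously. The arrows within $\Uc\setminus\Rc$ form no cycle, so the trajectory on $\Rc$ determines the trajectory of every other gate. A periodic state is therefore determined by its restriction to $\Rc$. This gives the two bounds by $2^R$, and shows that an attractor has the same period as its restriction to $\Rc$.

With the frozen values in place, the dynamics on a loop of length $\ell$ is a bijection whose order divides $2\ell$. After complementing the states of some gates, it is a rotation with no negation or with one negation. In the first case the state with a single $1$ has period $\ell$. In the second case the zero state has period $2\ell$. Hence $L_n^{\max}\ge\ord\pi$. The joint dynamics on the loops has at least $2^\Lambda/(2\ord\pi)$ orbits, and each of them is the restriction of an attractor. If $B=0$, the arrows define a surjection of $\Rc$ onto itself, so $\Rc$ is the union of the loops. This proves the synchronous statements.

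For the asynchronous dynamics, fix the frozen values and put each positive loop in one of its two fixed states. We obtain $2^{\cyc^+}$ disjoint closed sets of states, each of which contains an attractor.

Conversely, let $\mathcal S$ consist of the branching relevant gates and one gate from each positive loop. From any state, perform the following updates.
\begin{itemize}
\item Update the frozen gates in the order in which they freeze.
\item On each negative loop, fix a gate and update the others in turn, so that each agrees with its target. If the fixed gate is in state $1$, update it, which flips it, and go round once more.
\item Update the remaining gates outside $\mathcal S$, each after those of its targets that are among them. This is possible because their arrows form no cycle.
\end{itemize}
The final state depends only on the initial state on $\mathcal S$. Every attractor contains one of these at most $2^{|\mathcal S|}$ states, and distinct attractors are disjoint.
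\end{proof}

\subsection{Proof of the main theorems, subject to the analysis of the explorations}

We assume Condition \ref{cond} from here on. The first two results below are proved in Section \ref{sec:mclt}.

\begin{thm}[Brownian limit of the adapted process]\label{thm:brown}
In the $J_1$-topology,
\[
\big(n^{-1/3}S_n(\lfloor tn^{2/3}\rfloor)\big)_{t\ge0}\dto\big(W(t)+\lambda t-\beta t^2\big)_{t\ge0}.
\]
Moreover, $n^{-2/3}U\dto\zeta$.
\end{thm}

Let $k_2$ and $k_3$ be the numbers of gates in $\Uc$ with $d_v=2$ and with $d_v\ge3$.

\begin{lem}[Concentration of the number of branching gates]\label{lem:conc}
We have $k_3=\Op(1)$ and
\[
k_2/\sqrt U-\gamma\,(n^{-2/3}U)^{3/2}\pto0.
\]
\end{lem}

The next two results are proved in Section \ref{sec:rel}, and the last one in Section \ref{sec:trans}.

\begin{prop}[Relevant gates]\label{prop:rel}
Consider deterministic sets $\Uc$ and numbers $1\le d_v\le K$ such that $U\to\infty$, $k_2/\sqrt U\to\alpha\in[0,\infty)$ and $k_3/\sqrt U\to0$. Give the arrows independent uniform targets in $\Uc$. Then
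\[
(R/\sqrt U,\ B)\dto(\theta_\alpha,\ \Pi(\alpha\theta_\alpha)).
\]
\end{prop}

\begin{prop}[Loops]\label{prop:loops}
We have $\Lambda=\Tp(n^{1/3})$. Given the set of gates on loops, $\pi$ is a uniform permutation of it. Given $\pi$, the loops are positive independently with probability $1/2$.
\end{prop}

\begin{prop}[Periods after the transient]\label{prop:trans}
There is $c>0$ with the following property. W.h.p.\ one can assign to the loops, of lengths $\ell_1,\ell_2,\dots$, positive integers $p_1,p_2,\dots$ such that $p_i$ divides both $2\ell_i$ and $L_n$, and $\sum_i\log p_i\ge c\log^2n$.
\end{prop}

We use the following facts about a uniform permutation $\pi$ of $s$ points; see \cite{ABT03}.
\begin{enumerate}[label=(P\arabic*)]
\item $\cyc\pi$ is distributed as a sum of independent Bernoulli variables with means $1/i$, $1\le i\le s$.
\item The mean number of cycles of length $\ell\le s$ is $1/\ell$. If $\ell+\ell'\le s$, the mean number of ordered pairs of distinct cycles with lengths $\ell$ and $\ell'$ is $1/(\ell\ell')$.
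\item As $s\to\infty$, $\log\ord\pi=(\frac12+\op(1))\log^2s$ (Erd\H os and Tur\'an \cite{ErdTur65}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main2} subject to Theorem \ref{thm:brown}, Lemma \ref{lem:conc} and Proposition \ref{prop:rel}]
By Theorem \ref{thm:brown} and Lemma \ref{lem:conc},
\[
\big(n^{-2/3}U,\ k_2/\sqrt U,\ k_3/\sqrt U\big)\dto\big(\zeta,\ \gamma\zeta^{3/2},\ 0\big).
\]
By the Skorokhod representation theorem we may assume that this convergence is almost sure. Lemma \ref{lem:indep}(b) allows us to apply Proposition \ref{prop:rel} conditionally on $\Uc$ and $(d_v)$. Dominated convergence gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} subject to Theorem \ref{thm:main2} and Propositions \ref{prop:loops} and \ref{prop:trans}]
Since $\log\Lambda=\frac13\log n+\Op(1)$, fact (P3) gives
\begin{equation}\label{eq:ord}
\log\ord\pi=\big(\tfrac1{18}+\op(1)\big)\log^2n .
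\end{equation}
By Lemma \ref{lem:det}, $\Lambda-\Op(\log^2n)\le\log_2A_n\le R$. Both $\Lambda$ and $R$ are $\Tp(n^{1/3})$, which proves (i).

For (ii), note that $\prod_ip_i/\lcm_ip_i$ divides $\prod_i(2\ell_i)/\lcm_i(2\ell_i)$. Indeed, for each prime, the sum of the exponents minus their maximum is non-decreasing in every exponent. Since $L_n$ is a multiple of $\lcm_i p_i$,
\[
\log L_n\ge\sum_i\log p_i-\Delta-(\log 2)\cyc\pi,\qquad \Delta:=\sum_i\log\ell_i-\log\ord\pi\ge0.
\]
By (P2), $\E[\sum_i\log\ell_i\mid\Lambda]=\frac12\log^2\Lambda+O(1)$. By (P3), $\E[\log\ord\pi\mid\Lambda]\ge(\frac12-o(1))\log^2\Lambda$ as $\Lambda\to\infty$. Markov's inequality gives $\Delta=\op(\log^2n)$, and (P1) gives $\cyc\pi=\Op(\log n)$. Now (ii) follows from Proposition \ref{prop:trans}.

The estimates in (iii) follow from Lemma \ref{lem:det} and \eqref{eq:ord}. By Theorem \ref{thm:main2}, $\P(B=0)\to\P(\Pi(\alpha\theta_\alpha)=0)$. To see that this limit is positive, fix $\alpha$. The increments of $\Pi(\alpha t)-\Pi'(t^2/2)$ after time $1$ have a finite supremum, which is smaller than some constant $r$ with positive probability. Independently, $\Pi(\alpha)=0$ and $\Pi'(1/2)\ge r$ with positive probability. On these events $\theta_\alpha\le1$, and so $\Pi(\alpha\theta_\alpha)=0$.

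For (iv), Lemma \ref{lem:det} gives $\log_2A^{\rm as}_n=\cyc^++\Op(1)$. Given $\Lambda$, the variable $\cyc^+$ is distributed as a sum of independent Bernoulli variables with means $1/(2i)$, $i\le\Lambda$. Its conditional mean and variance are both $\frac16\log n+\Op(1)$, and the central limit theorem applies.
\end{proof}

\section{The martingale central limit theorem}\label{sec:mclt}

We use the following consequence of \cite[Theorem 18.2]{Bil99}.

\begin{thm}[Martingale functional central limit theorem]\label{thm:fclt}
Let $Y_n$ be martingales started at $0$, with increments $\Delta Y_n(m)$. Suppose that for every $t>0$,
\[
n^{-2/3}\sum_{m\le tn^{2/3}}\E[\Delta Y_n(m)^2\mid\text{past}]\pto t,\qquad n^{-4/3}\sum_{m\le tn^{2/3}}\E[\Delta Y_n(m)^4]\to0.
\]
Then $(n^{-1/3}Y_n(\lfloor tn^{2/3}\rfloor))_{t\ge0}\dto W$ in the $J_1$-topology.
\end{thm}

\subsection{Variance and drift of the adapted process}

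The coefficients of $f_n$ converge to those of $f$. Condition \ref{cond} therefore gives, for large $n$,
\begin{equation}\label{eq:fn}
f_n(x)\le x+Cn^{-1/3}x-cx^2\qquad(0\le x\le1).
\end{equation}
In particular $F_m\le1-c$ for all $m\le n$, after decreasing $c$.

Given the past, $N(m)-N(m-1)$ is binomial with $n-N(m-1)$ trials and success probability $\rho_m=(F_m-F_{m-1})/(1-F_{m-1})$. It follows that
\[
Y_n(m)=\frac{N(m)-nF_m}{1-F_m}
\]
is a martingale. Its increment is this binomial variable, centred and divided by $1-F_m$. Also
\begin{equation}\label{eq:decomp}
S_n(m)=(1-F_m)Y_n(m)+nF_m-m,\qquad \E[Y_n(m)^2]=\frac{nF_m}{1-F_m}\le Cm.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:brown}]
Fix $t$. Uniformly in $m\le tn^{2/3}$, we have $n\rho_m\to1$, $F_m\to0$ and $N(m)/n\pto0$. The conditional variances of the increments of $Y_n$ thus tend to $1$ uniformly in probability, and their fourth moments are bounded. Hence Theorem \ref{thm:fclt} applies. In the same range, with $m=sn^{2/3}$,
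\[
n^{-1/3}(nF_m-m)=\lambda s-\beta s^2+o(1).
\]
The convergence of the process now follows from \eqref{eq:decomp}.

We next exclude late zeros. By \eqref{eq:fn}, $nF_m-m\le-cm^2/n$ for all $m\ge An^{2/3}$, provided $A$ is large. For $y\ge An^{2/3}$, Doob's inequality gives
\[
\P\big(S_n(m)\ge0\text{ for some }m\in[y,2y]\big)\le\frac{Cy}{(cy^2/n)^2}\le\frac{Cn^2}{y^3}.
\]
Summing over $y=2^iAn^{2/3}$, we get $\P(U\ge An^{2/3})\le C/A^3$.

Put $X(t)=W(t)+\lambda t-\beta t^2$ and fix $r>0$. The variable $X(r)$ has a density and is independent of the later increments. So the supremum of $X$ over $[r,A]$ has no atom at $0$, and
\[
\P\Big(\max_{rn^{2/3}\le m\le An^{2/3}}S_n(m)\ge0\Big)\to\P\Big(\max_{r\le t\le A}X(t)\ge0\Big).
\]
Letting $A\to\infty$, we obtain $\P(U\ge rn^{2/3})\to\P(\zeta\ge r)$.
\end{proof}

\subsection{Concentration of the number of branching gates}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
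Condition on $\Fil$ and put $x=U/n$, so that $x=\Tp(n^{-1/3})$. By Lemma \ref{lem:indep}(a), the numbers $d_v$, $v\in\Uc$, are independent. A gate has three or more labels in $[U]$ with unconditional probability $O(x^3)$, and $\P(\tau_v\le m)=(1+o(1))m/n$ for $m=o(n)$. Hence
\[
\P(d_v=2\mid\Fil)=(\gamma+\op(1))x,\qquad \P(d_v\ge3\mid\Fil)\le Cx^2.
\]
The conditional mean of $k_3$ is at most $CU^3/n^2=\Op(1)$. The conditional mean of $k_2$ is $(\gamma+\op(1))U^2/n$, and its conditional variance is no larger. As $U^2/n=(n^{-2/3}U)^{3/2}\sqrt U$, Chebyshev's inequality completes the proof.
\end{proof}

\section{Scaling limit of the number of relevant gates}\label{sec:rel}

\subsection{The second exploration}

The set $\Rc$ is usually found by repeatedly deleting a gate that is not a target. Again we run this process from its small end.

Let $D=\sum_{v\in\Uc}d_v$, and let $\eta_1,\eta_2,\dots$ be independent and uniform in $\Uc$. Put
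\[
\Hc(j)=\{\eta_1,\dots,\eta_j\},\qquad Z(j)=\sum_{v\in\Hc(j)}d_v-j,\qquad J=\max\{0\le j\le D:Z(j)\ge0\}.
\]
Since $Z(D)\le0$ and $Z$ decreases by at most one in a step, $Z(J)=0$.

\begin{lem}[Reversal of the second reduction]\label{lem:rev}
If the arrows have independent uniform targets, then $\Rc$ has the same law as $\Hc(J)$.
\end{lem}

\begin{proof}
Fix an order of the arrows. For $j=D,D-1,\dots,J+1$ in turn, give the number $j$ to the first unnumbered arrow that leaves a gate outside $\Hc(j)$. Such an arrow exists: these gates have $D-j-Z(j)>D-j$ arrows, and only $D-j$ arrows have been numbered. All the arrows numbered in this way leave gates outside $\Hc(J)$, and those gates have exactly $D-J$ arrows. Number the remaining arrows, which are those of $\Hc(J)$, from $1$ to $J$ in the fixed order. Give arrow number $j$ the target $\eta_j$.

The targets determine $(\eta_1,\dots,\eta_D)$. Indeed, at stage $j$ the targets of the unnumbered arrows form the set $\Hc(j)$, which determines both $Z(j)$ and the next arrow. The construction is thus a bijection of $\Uc^D$, and the targets are independent and uniform.

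Every gate of $\Hc(J)$ is the target of an arrow from $\Hc(J)$, so $\Hc(J)\subseteq\Rc$. Conversely, $\Rc\subseteq\Hc(D)$. If $j>J$ and $\Rc\subseteq\Hc(j)$, then no arrow numbered $j$ or higher leaves $\Rc$. All the arrows from $\Rc$ then have their targets in $\Hc(j-1)$, and so $\Rc\subseteq\Hc(j-1)$. By induction $\Rc=\Hc(J)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rel}]
Let $\sigma(j)=j-|\Hc(j)|$ count the repetitions, so that
\[
Z(j)=\sum_{v\in\Hc(j)}(d_v-1)-\sigma(j).
\]
Fix $A$ and consider $j\le A\sqrt U$. W.h.p.\ no gate with $d_v\ge3$ is drawn in this range. Given the past, $\eta_{j+1}$ is a repetition with probability $(j-\sigma(j))/U$. It is a new gate with $d_v=2$ with probability $(k_2-b(j))/U$, where $b(j)$ counts the gates of this kind in $\Hc(j)$.

Both $\sigma(j)$ and $b(j)$ have bounded means in this range. We can therefore couple these outcomes, with total error probability $O(U^{-1/2})$, to independent trials in which they have probabilities $j/U$ and $k_2/U$. Hence
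\begin{equation}\label{eq:poisson}
\big(b(\lfloor t\sqrt U\rfloor),\ \sigma(\lfloor t\sqrt U\rfloor)\big)_{t\le A}\dto\big(\Pi(\alpha t),\ \Pi'(t^2/2)\big)_{t\le A},
\end{equation}
and w.h.p.\ $Z=b-\sigma$ in this range.

We now exclude late zeros. For an integer $2\le y\le D$, recall that $D\le KU$, so
\[
\E[\sigma(y)]=\sum_{i<y}\big(1-(1-1/U)^i\big)\ge cy^2/U.
\]
Resampling one draw changes $\sigma(y)$ by at most one, and does so with probability at most $2y/U$. The Efron--Stein inequality gives $\operatorname{Var}\sigma(y)\le y^2/U$.

Let $b'$ be the number of $i\le2y$ for which $\eta_i$ is branching. Then $\E[b']\le Cy/\sqrt U$, and $Z(j)\le Kb'-\sigma(y)$ for all $j\in[y,2y]$. By the inequalities of Chebyshev and Markov,
\[
\P\big(Z(j)\ge0\text{ for some }j\in[y,2y]\big)\le CU/y^2+C\sqrt U/y.
\]
Summing over dyadic values of $y$, we obtain $\P(J\ge A\sqrt U)\le C/A$ for $A\ge1$.

The two limiting processes in \eqref{eq:poisson} have no common jump, and $\theta_\alpha$ is a jump time of the second. Together with the last bound, this gives $(J/\sqrt U,b(J))\dto(\theta_\alpha,\Pi(\alpha\theta_\alpha))$. Finally $|\Hc(J)|=J-\sigma(J)=J-\Op(1)$, and w.h.p.\ $\Hc(J)$ contains exactly $b(J)$ branching gates. Lemma \ref{lem:rev} completes the proof.
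\end{proof}

\subsection{The loops}

\begin{proof}[Proof of Proposition \ref{prop:loops}]
Condition on $\Fil$ and $(d_v)$, and put $k=k_2+k_3$. Fix a set of $\ell$ non-branching gates and a permutation of it. Its cycles are exactly the loops if two things happen. First, the $\ell$ arrows must follow the permutation, which has probability $U^{-\ell}$. Second, the arrows of the other non-branching gates must form a forest rooted at these $\ell$ gates and the $k$ branching ones. By Cayley's formula for rooted forests, this has probability $(k+\ell)/U$.

The product does not depend on the permutation, so $\pi$ is conditionally uniform. Summing over sets and permutations and telescoping,
\[
\P(\Lambda\ge\ell\mid\Fil,(d_v))=\prod_{i=0}^{\ell-1}\Big(1-\frac{k+i}U\Big),\qquad 0\le\ell\le U-k+1.
\]
This lies between $1-\ell(k+\ell)/U$ and $\exp(-\ell(\ell-1)/(2U))$. Since $k=\Op(\sqrt U)$, we get $\Lambda=\Tp(\sqrt U)=\Tp(n^{1/3})$.

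Negating the arrow slot of one gate of a loop changes the sign of that loop and of no other. The claim on the signs therefore follows from Lemma \ref{lem:indep}(c).
\end{proof}

\section{The attractor reached from a given state}\label{sec:trans}

It remains to prove Proposition \ref{prop:trans}. We condition on the initial state. The \emph{side inputs} of a loop are the gates read by those slots of its gates that carry no arrow.

We show that for a positive fraction of the short loops, the side inputs freeze quickly and their states are not influenced by $\Uc$. On such a loop, a single random negation produces a long period with probability at least $1/2$.

\subsection{The speed of freezing}

\begin{lem}[Speed of freezing]\label{lem:speed}
There is a constant $C_1$ such that the $\Fil$-measurable event
\[
\mathcal E=\big\{1\le U\le n^{2/3}\log n,\ \ m_j\le C_1n/j\text{ for }1\le j\le n^{1/7}\big\}
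\]
holds w.h.p.
\end{lem}

\begin{proof}
The bounds on $U$ follow from Theorem \ref{thm:brown}. By \eqref{eq:decomp} and Doob's inequality, w.h.p.\ $N(m)\le nF_m+n^{2/3}$ for all $m$. Then \eqref{eq:fn} shows that $x_j=m_j/n$ satisfies
\[
x_{j+1}\le x_j-cx_j^2+Cn^{-1/3}.
\]
As long as $x_j\ge n^{-1/7}$, the right-hand side is at most $x_j-cx_j^2/2$, so that $1/x_{j+1}\ge1/x_j+c/2$. The sequence is non-increasing, and hence $x_j\le\max(2/(cj),n^{-1/7})$.
\end{proof}

\subsection{Influence of the unfrozen gates}

Let $T\le n^{1/7}$. A \emph{bridge} is a sequence of distinct gates $w_0,w_1,\dots,w_r$, with $1\le r\le T$, such that $w_0\in\Uc$ and, for each $j\ge1$, the gate $w_j$ lies in $\Uc_j\setminus\Uc$ and has $w_{j-1}$ as an input. A frozen gate is \emph{exposed} if it is the last gate of a bridge.

\begin{lem}[Unexposed gates]\label{lem:unexp}
Let $u$ be frozen and not exposed. The negations of Lemma \ref{lem:indep}(c) do not change $x_u(t)$ for any $t\le T$.
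\end{lem}

\begin{proof}
Compare the two trajectories, which start from the same state. Suppose that they differ at a frozen gate at time $s$. Then $s\ge1$, the gate belongs to $\Uc_s$ by \eqref{eq:settle}, and the trajectories differ at one of its inputs at time $s-1$.

Start from a difference at $u$ at a time $t\le T$, and iterate. We must meet $\Uc$ before reaching time $0$. This gives a walk from $u$ to $\Uc$ along inputs, in which the gate $j\ge1$ steps before the end lies in $\Uc_j\setminus\Uc$. Erasing cycles moves the remaining gates closer to the end. As the sets $\Uc_j$ decrease, we obtain a bridge ending at $u$, a contradiction.
\end{proof}

\begin{lem}[Exposure is rare]\label{lem:rare}
There is a constant $C_2$, not depending on $T$, with the following property. Condition on $\Fil$ and on $(\chi_v,\xi_v)_{v\in\Uc}$. On $\mathcal E$, each frozen gate is exposed with probability at most $CT^{C_2+1}n^{-1/3}\log n$.
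\end{lem}

\begin{proof}
We first bound the law of the labels of a gate $v$ given $\tau_v=m\le n$. One of its labels must equal $m$.

Suppose that $m\le n/2$. The numbers $a_j$ increase with $j$, so differentiating \eqref{eq:f} gives $f_n'(x)\ge f_n'(0)(1-x)^{K-1}$. Hence $\P(\tau_v=m)\ge c/n$. For $y\ne m$, the probability that both $m$ and $y$ occur among the labels is at most $K^2/n^2$. So, given $\tau_v=m$, each $y\ne m$ occurs as a label with probability at most $C/n$.

Suppose that $m>n/2$. The event $\{\tau_v=m\}$ is unaffected by changing a label smaller than $m$ to another such label. So each $y<m$ occurs as a label with conditional probability at most $K/(m-1)\le C/n$.

Now fix $r$ and count the bridges that end at a given gate $w_r$, choosing $w_{r-1},\dots,w_0$ in turn. The gates are distinct, so by Lemma \ref{lem:indep}(a) each choice uses fresh independent labels.

For $j\ge2$, the gate $w_{j-1}$ must have position at most $m_{j-1}$. If $\tau_{w_j}\le n/2$, the expected number of choices is at most $1+Cm_{j-1}/n$. Otherwise $m_{j-1}\ge\tau_{w_j}>n/2$, so $j-1\le2C_1$, and there are at most $K$ choices. In both cases the expected number is at most $1+C_2/(j-1)$ for a suitable $C_2$.

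At the last step, $U<\tau_{w_1}\le n$ and $w_0$ must have position at most $U$. The expected number of choices is at most $CU/n$. The expected number of bridges is therefore at most
\[
\sum_{r\le T}\frac{CU}n\prod_{i=1}^{r-1}\Big(1+\frac{C_2}i\Big)\le CT^{C_2+1}n^{-1/3}\log n.\qedhere
\]
\end{proof}

\subsection{Long periods}

From now on $T=n^\delta$, where $\delta=\min\{1/7,\ 1/(4C_2+8)\}$. A loop is \emph{short} if its length $\ell$ lies in $[T^{1/2},T]$. A short loop is \emph{quiet} if all its side inputs lie outside $\Uc_q$, where $q=\lfloor\ell/10\rfloor$.

List the gates of a quiet loop as $v_1,\dots,v_\ell$, where the arrow of $v_i$ points to $v_{i-1}$, and $v_0=v_\ell$ is the gate with the smallest name. By \eqref{eq:settle}, from time $q$ on each of these gates copies or negates its target. The sequence $(x_{v_\ell}(t))_{t\ge q}$ is thus periodic. We call its least period the \emph{period of the loop}. It divides both $2\ell$ and $L_n$.

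\begin{lem}[One negation suffices]\label{lem:flip}
Consider a quiet loop with no exposed side input, and put $i_0=\lceil\ell/2\rceil$. Let $p$ be its period, and let $p'$ be its period after the arrow slot of $v_{i_0}$ has been negated. Then $\max(p,p')>\sqrt\ell/2$.
\end{lem}

\begin{proof}
Let $y(t)$ and $y'(t)$ be the states of $v_\ell$ in the two networks. The side inputs have the same states in both at all times, by Lemma \ref{lem:unexp} up to time $q$ and by \eqref{eq:settle} afterwards.

For $t\le\ell$, the state of $v_\ell$ at time $t$ is computed from the initial state of $v_{\ell-t}$ by the gates $v_{\ell-t+1},\dots,v_\ell$ in turn. If $t\le\ell-i_0$, the gate $v_{i_0}$ is not used, and so $y(t)=y'(t)$.

For $t=\ell$, the computation reaches $v_{i_0-1}$ at time $i_0-1\ge q$, with the same value in both networks. From then on every gate copies or negates, and only $v_{i_0}$ acts differently in the two networks. Hence $y(\ell)\ne y'(\ell)$.

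The sequence $(y(t)+y'(t)\bmod2)_{t\ge q}$ has period $pp'$. It vanishes at the first $\ell-i_0-q+1\ge\ell/4$ times, but not identically. Therefore $pp'>\ell/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
We reveal the network in four stages.

First reveal $\Fil$ and the arrows. W.h.p.\ $\mathcal E$ holds and $\Lambda\ge2T$. Given such a $\Lambda$, fact (P2) shows that the number of short loops has mean $\frac12\log T+o(1)$, and variance equal to its mean. So w.h.p.\ there are between $\frac13\log T$ and $\log T$ short loops.

Next reveal $(\chi_v,\xi_v)$ for $v\in\Uc$. These pairs are still independent. By Lemma \ref{lem:indep}(b), knowing the target of the arrow of a non-branching gate gives no information on its other labels. For a fixed $m\le n/2$, the unconditional probability that $\chi_v^{(m)}$ depends on exactly one slot is at least $cm/n$. The probability that one slot has label at most $m$ and another has label at most $y$ is at most $K^2my/n^2$.

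Take $m=U$ and $y=m_q$. On $\mathcal E$, a gate of a short loop of length $\ell$ reads a side input in $\Uc_q$ with conditional probability at most $Cm_q/n\le C/\ell$. The short loops are therefore quiet independently, each with probability at least $(1-C/\ell)^\ell\ge c$. W.h.p.\ at least $c\log T$ of them are quiet, with a smaller $c$.

Then reveal the frozen gates. The quiet loops have at most $KT\log T$ side inputs, all of them frozen. By Lemma \ref{lem:rare}, the probability that one of them is exposed is at most
\[
CT^{C_2+2}n^{-1/3}\log^2n\le Cn^{-1/12}\log^2n\to0.
\]

Finally, toss an independent fair coin for each short loop, and on heads negate the arrow slot of its gate $v_{i_0}$. By Lemma \ref{lem:indep}(c) the new network has the same law as the old one. It also has the same quiet loops and the same exposed gates. By Lemma \ref{lem:unexp}, the period of each quiet loop depends only on its own coin. By Lemma \ref{lem:flip}, this period exceeds $\sqrt\ell/2\ge T^{1/4}/2$ with probability at least $1/2$.

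Hence w.h.p.\ at least $c\log T$ loops have period larger than $T^{1/4}/2$, after decreasing $c$ once more. Let $p_i$ be the period for these loops, and put $p_i=1$ for the others. Since $\log T=\delta\log n$, the proposition follows.
\end{proof}

\end{document}
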